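\documentclass[10pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{mydef}[theorem]{Definition}
\newtheorem{constr}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ooo}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\pr}{pr}

\title{Fourier--Mukai partners, prestacks and lifts to characteristic zero}
\author{Claude}
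\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that liftability to characteristic zero is not a derived invariant, answering a question of Lieblich. Over any algebraically closed field $k$ of characteristic $p>0$, we construct derived equivalent smooth projective varieties $X$ and $Y$ such that $X$ has a projective lift over $W(k)[\sqrt p]$, whereas $Y$ does not lift, even infinitesimally, to any ring in which $p\neq 0$. The structure sheaf of $Y$ does lift to characteristic zero as a prestack, and every such lift has both noncommutative multiplications and nontrivial twists. A second pair of varieties shows that even a projective lift of $X$ over $W(k)$ does not imply that $Y$ has an algebraic lift to characteristic zero.
\end{abstract}

\tableofcontents

\section{Introduction}

In \cite{GS}, Gerstenhaber and Schack studied the deformations of a variety $Y$ through its presheaf of coordinate rings. The resulting theory is larger than the classical one, and its natural objects are prestacks \cite{LV,Low,DL}. One deforms the multiplications $m$ on affine opens and the restrictions $f$ between them, and one allows the restrictions to compose only up to twists $c$. Dinh Van, Hermans and Lowen \cite{DHL} showed that the axioms for a triple $(m,f,c)$ form a single Maurer--Cartan equation, which makes sense over any commutative ring. For smooth $Y$ in characteristic zero, the first order solutions are classified by
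\begin{equation}\label{eqhkr}
HH^2(Y)\cong H^0(Y,\Lambda^2T_Y)\oplus H^1(Y,T_Y)\oplus H^2(Y,\ooo_Y),
\end{equation}
where the middle term accounts for the deformations of $Y$ as a scheme.

The left hand side of \eqref{eqhkr} depends only on the derived category of $Y$, but an equivalence may mix the three summands \cite{Toda,BBP}. In this paper we ask whether the derived category at least remembers the \emph{existence} of commutative solutions. The natural test is in mixed characteristic, where there is no trivial solution to start from. There the problem takes the form of a question of Lieblich (see \cite{Moore,Kur}):
\begin{quote}
\emph{Let $X$ and $Y$ be derived equivalent smooth projective varieties in characteristic $p>0$. If $X$ lifts to characteristic zero, does $Y$?}
\end{quote}
Recent work gives partial positive answers. Moore \cite{Moore} proved that liftability along square-zero extensions of the ground field is a derived invariant for $p\ne2$, and found cases in which the whole deformation functor is one. Kurama \cite{Kur} answered the question under a cohomological vanishing hypothesis. On the other hand, Addington, Bragg and Petrov \cite{AB} showed that Hodge numbers are not derived invariants in positive characteristic.

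We prove that the answer is negative in every characteristic. Our main result (Theorem \ref{thmmain}) provides smooth projective varieties $X$ and $Y$, over any algebraically closed field $k$ of characteristic $p$, such that
\begin{enumerate}
\item $X$ and $Y$ are derived equivalent;
\item $X$ has a smooth projective lift over $W(k)[\sqrt p]$, and in fact over every ramified complete discrete valuation ring of characteristic zero with residue field $k$;
\item neither $Y$ nor any smooth proper variety birational to $Y$ lifts to a noetherian local ring in which $p\neq0$.
\end{enumerate}
In particular $Y$ has no formal lift to characteristic zero, however ramified. The failure already occurs over a ring whose maximal ideal has cube zero, that is, immediately beyond the range of Moore's theorem. For algebraic lifts, ramification can be avoided as well. In Theorem \ref{thmunram} we give a second derived equivalent pair in which one variety has a projective lift over $W(k)$, while the other has no proper lift over any discrete valuation ring of characteristic zero.

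The lift of $X$ does leave a trace on $Y$, and prestacks are what is needed to see it. In Theorem \ref{thmprestack} we show that $\ooo_Y$ lifts to a prestack $(m,f,c)$ over $W(k)[\sqrt p]$, and that over a ring in which $p\ne0$ there is no solution with $m$ commutative and no solution with $c=1$. Thus $Y$ lifts to characteristic zero as a noncommutative space, but neither as a scheme, nor as a scheme with a gerbe, nor as a sheaf of associative algebras.

Let us describe the phenomenon on which the construction is modelled. A supersingular elliptic curve $E$ does not lift to characteristic zero together with all its endomorphisms, and neither does $E\times E$ with the diagonal action of $\End(E)$. The surface $E\times E^{(p)}$ does lift: it is special in the sense of Drinfeld, and corresponds to a node $xy=p$ on a Shimura curve \cite{BC}. So modifying one factor of a product can destroy liftability. We arrange for this modification to be \emph{duality}, which preserves derived categories, and for the endomorphisms to come from a \emph{finite group} $G$, so that they can be recorded in a projective variety.

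In \S\ref{parabelian} we construct abelian varieties $A$ and $A'$ with an action of a wreath product $G$, such that $A\times A'$ lifts equivariantly to characteristic zero while $A\times A'^\vee$ does not lift modulo $p^2$. In \S\ref{parpartners} we put
\[
X=(A\times A'\times Z)/G,\qquad Y=(A\times A'^\vee\times Z)/G,
\]
where $Z$ is a surface with a free action of $G$, and we deduce the two theorems on schemes. In \S\ref{parprestacks} we transport lifts along Fourier--Mukai transforms and prove the theorem on prestacks. Two standard tools are recalled in the appendices.

Several ideas are borrowed. The use of free quotients to produce nonliftable varieties goes back to Serre \cite{Ser61}. Isogenies with kernel a power of $\alpha_p$ are a well known source of obstructions to lifting endomorphisms \cite{CCO}. The closest earlier construction is due to Petrov, who used abelian varieties with an action of a cyclic group of order prime to $p$ to violate Hodge symmetry \cite{Pet}, and combined them with duality in his appendix to \cite{AB}. The obstruction in Theorem \ref{thmunram} is of his type. What we add are two ways of lifting a product whose factors need not lift (Propositions \ref{propram} and \ref{propunram}), and a group of order divisible by $p$ for which the obstruction becomes infinitesimal (Proposition \ref{propobstr}).

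One variant of the question remains open. We do not know whether the existence of a \emph{formal} lift over the \emph{unramified} ring $W(k)$ is a derived invariant: the first example uses ramification, and the second one uses algebraicity.

\medskip
\noindent\emph{Conventions.}

Throughout, $k$ is an algebraically closed field of characteristic $p>0$ and $W=W(k)$. All local base rings have residue field $k$. An artinian one is called a \emph{test ring}; it is canonically a $W$-algebra. A \emph{lift} of a $k$-scheme over $R$ is a flat $R$-scheme with an identification of its closed fibre.

For a finite group $G$, a \emph{$G$-abelian scheme} is an abelian scheme on which $G$ acts by group automorphisms. On the dual, $g$ acts by $(g^{-1})^\vee$. For a finite dimensional $kG$-module $N$, we write $N^*$ for its dual, $N^{(p)}$ for its Frobenius twist and $[N]$ for its class in the Grothendieck group.

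\section{Abelian varieties with symmetries}\label{parabelian}

In this section we solve the problem for abelian varieties with a group action. In \S\ref{subparA} we introduce a family of quotients $A(M,N)$ of powers of a supersingular elliptic curve and compute their Lie algebras. In \S\ref{subparlift} we show that suitable products of two of them lift to characteristic zero. In \S\ref{subparobstr} we choose $G$, $M$ and $N$ so that this fails once one of the factors is dualised.

\subsection{The abelian varieties $A(M,N)$}\label{subparA}

Fix a supersingular elliptic curve $E$ over $k$ and a basis of $\Lie(E)$. The kernel of Frobenius on $E$ is $\alpha_p$, and $\End(E)$ is a maximal order in the quaternion algebra ramified at $p$ and $\infty$. This order has a unique maximal two-sided ideal containing $p$, with residue field $\F_{p^2}$. Hence the derivative $\End(E)\to k$ has image $\F_{p^2}$.

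\begin{lemma}\label{lemSL}
Every matrix in $\SL_r(\F_{p^2})$ is the derivative of an automorphism of $E^r$.
\end{lemma}
\begin{proof}
It is a product of elementary matrices, and these lift to elementary matrices over $\End(E)$.
\end{proof}

Let $G$ be a finite group and $M$ a \emph{$G$-lattice}, that is, a $\Z[G]$-module which is free of finite rank over $\Z$. Then $E\otimes M$ is a $G$-abelian variety with Lie algebra $M_k:=M\otimes k$ and dual $E\otimes M^*$. Its Frobenius kernel is $\alpha_p\otimes M$, whose subgroup schemes correspond bijectively to the subspaces $N\subseteq M_k$. We write $\alpha_N$ for the subgroup with Lie algebra $N$.

\begin{mydef}
For a $G$-stable subspace $N\subseteq M_k$, we define the $G$-abelian variety
\[
A(M,N):=(E\otimes M)/\alpha_N.
\]
\end{mydef}

Let $\sigma:M_k\to M_k$ be the map $m\otimes\lambda\mapsto m\otimes\lambda^p$. The subspace $N^\sigma:=\sigma(N)$ is again $G$-stable, and it is isomorphic to $N^{(p)}$. We say that $N$ is \emph{defined over $\F_{p^2}$} if it is spanned by elements of $M\otimes\F_{p^2}$, or equivalently if $\sigma^2(N)=N$.

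\begin{prop}\label{propLie}
For $A=A(M,N)$, we have
\[
[\Lie A]=[M_k]-[N]+[N^\sigma],\qquad [\Lie A^\vee]=[M_k^*]+[N^*]-[(N^\sigma)^*].
\]
\end{prop}
\begin{proof}
Put $C=E\otimes M$ and let $\varphi:C\to A$ be the quotient map. The relative Frobenius of $C$ factors as $F_C=\varphi'\varphi$ for an isogeny $\varphi':A\to C^{(p)}$, and then $F_A=\varphi^{(p)}\varphi'$. We obtain an equivariant exact sequence
\[
0\longrightarrow (\alpha_p\otimes M)/\alpha_N\longrightarrow\ker F_A\longrightarrow\alpha_N^{(p)}\longrightarrow0 .
\]
The functor $\Lie$ is exact on commutative group schemes of height at most one, and $\Lie(\ker F_A)=\Lie A$. This gives the first formula.

The lattice $H^1_{\mathrm{cris}}(A/W)$ spans the same representation of $G$ over $W[1/p]$ as $H^1_{\mathrm{cris}}(C/W)\cong (M^*\otimes W)^2$. By the Brauer--Nesbitt theorem, its reduction $H^1_{\mathrm{dR}}(A)$ has class $2[M_k^*]$. The second formula now follows from the first and the Hodge sequence
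\[
0\longrightarrow(\Lie A)^*\longrightarrow H^1_{\mathrm{dR}}(A)\longrightarrow\Lie A^\vee\longrightarrow0.\qedhere
\]
\end{proof}

\subsection{Lifting products}\label{subparlift}

\subsubsection{Ramified lifts}
We call a complete discrete valuation ring $V$ of characteristic zero \emph{ramified} if $p\in\m_V^2$. By Deligne and Rapoport \cite[V.1, VI.6.9]{DR}, the universal deformation ring of the pair $(E,\alpha_p)$, consisting of an elliptic curve and a finite flat subgroup of order $p$, is $W[[x,y]]/(xy-p)$. If $V$ is ramified with uniformiser $\varpi$, then $x=\varpi$, $y=p/\varpi$ is a $V$-point of this ring. So $(E,\alpha_p)$ lifts to a pair $(\mathcal E,\mathcal K)$ over $V$.

\begin{prop}\label{propram}
Suppose that $N\subseteq M_k$ is $G$-stable and defined over $\F_{p^2}$. Then $A(M,N)\times A(M,N^\sigma)$ lifts to a projective $G$-abelian scheme over every ramified $V$.
\end{prop}
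\begin{proof}
Choose $\theta\in\F_{p^2}\setminus\F_p$, put $N_0=N\cap(M\otimes\F_{p^2})$, and consider the $G$-stable $\F_p$-subspace
\[
N_1=\{(a,b)\in (M/pM)^2\mid a+\theta b\in N_0\}.
\]
It has dimension $2\dim_kN$. As $\mathcal K$ is killed by $p$, we can form the $G$-stable finite flat subgroup
\[
\mathcal K\otimes_{\F_p}N_1\ \subseteq\ \mathcal K\otimes_{\F_p}(M/pM)^2\ \subseteq\ \mathcal E\otimes M^2 .
\]
Let $\mathcal C$ be the quotient of $\mathcal E\otimes M^2$ by this subgroup. It is a $G$-abelian scheme over $V$. Multiplication by $p$ induces a finite map $\mathcal C\to\mathcal E\otimes M^2$, so $\mathcal C$ is projective. Its closed fibre is $A(M^2,N_1\otimes k)$.

The invertible matrix $\left(\begin{smallmatrix}1&\theta\\1&\theta^p\end{smallmatrix}\right)$ acts on $M_k^2$ and sends $(a,b)\in N_1$ to $(u,\sigma u)$, where $u=a+\theta b\in N_0$. Hence it maps $N_1\otimes k$ into $N\oplus N^\sigma$, and onto it by dimensions. The same holds after dividing the first row by the determinant. By Lemma \ref{lemSL}, the resulting matrix is the derivative of an automorphism of $E^2$. This automorphism induces a $G$-equivariant automorphism of $E^2\otimes M=E\otimes M^2$ which carries $\alpha_{N_1\otimes k}$ to $\alpha_N\times\alpha_{N^\sigma}$. Therefore the closed fibre of $\mathcal C$ is equivariantly isomorphic to $A(M,N)\times A(M,N^\sigma)$.
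\end{proof}

\subsubsection{Unramified lifts}

\begin{prop}\label{propunram}
Let $M=\Z[G]$, and let $M_k=N\oplus N'$ for $G$-stable subspaces defined over $\F_{p^2}$. There is an equivariant isomorphism
\[
A(M,N)\times A(M,N')\cong(E\times E^{(p)})\otimes M.
\]
In particular, this product lifts to a projective $G$-abelian scheme over $W$.
\end{prop}
\begin{proof}
The Frobenius kernel of $E\otimes M$ is $\alpha_N\times\alpha_{N'}$. So we have an equivariant exact sequence
\begin{equation}\label{eqsplit}
0\longrightarrow E\otimes M\longrightarrow A(M,N)\times A(M,N')\longrightarrow E^{(p)}\otimes M\longrightarrow0,
\end{equation}
where the first map is given by the two quotient maps and the second is the difference of the two maps induced by Frobenius.

Forget the action for a moment. By Lemma \ref{lemSL}, an automorphism of $E\otimes M\cong E^{|G|}$ carries $N$ and $N'$ to complementary coordinate subspaces. Thus \eqref{eqsplit} is a product of sequences isomorphic to
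\[
0\longrightarrow E\xrightarrow{(F,1)}E^{(p)}\times E\xrightarrow{(1,-F)}E^{(p)}\longrightarrow0,
\]
and it admits a section $s$. Since $M=\Z[G]$, the formula $x\otimes g\mapsto g\cdot s(x\otimes1)$ defines an equivariant section. For the last statement, lift $E$ and $E^{(p)}$ to elliptic curves over $W$.
\end{proof}

\subsection{An infinitesimal obstruction}\label{subparobstr}

\subsubsection{The cyclic group}
Put $\ell=p^2+1$, let $t$ be a generator of $\Z/\ell$ and let $\zeta\in k$ be a primitive $\ell$-th root of unity. For $a\in\Z/\ell$, write $k_a\subseteq k[\Z/\ell]$ for the line on which $t$ acts by $\zeta^a$. We have $\sigma(k_a)=k_{pa}$. From now on we put
\begin{equation}\label{eqN}
N=k_1\oplus k_{-1},\qquad\text{so that}\qquad N^\sigma=k_p\oplus k_{-p}.
\end{equation}
The residues $\pm1,\pm p$ are distinct modulo $\ell$, and $p^2\equiv-1$. Hence $N$ and $N^\sigma$ are self-dual, have no constituent in common, and are defined over $\F_{p^2}$.

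\subsubsection{The wreath product}

\begin{constr}\label{constrwreath}
Choose $n\geq3$ such that $p\mid n$ and $p^2\nmid n$; for instance $n=p$ for odd $p$, and $n=6$ for $p=2$. The symmetric group $S_n$ on $\{0,\dots,n-1\}$ acts on $L=\{x\in\Z^n\mid\sum x_i=0\}$. We put
\[
G=(S_n)^{\Z/\ell}\rtimes\Z/\ell,\qquad M=\bigoplus_{j\in\Z/\ell}L_j ,
\]
where $L_j$ is a copy of $L$ acted upon by the $j$-th factor $S_n$, and $t$ shifts the summands. Since $p\mid n$, the invariant vector $(1,\dots,1)$ belongs to $L\otimes k$. Its $\ell$ copies span a subrepresentation $k[\Z/\ell]\subseteq M_k$, defined over $\F_p$, on which $G$ acts through $\Z/\ell$. We thus regard $N$ and $N^\sigma$ as $G$-stable subspaces of $M_k$, and we put
\[
A=A(M,N),\qquad A'=A(M,N^\sigma),\qquad B=A\times A'^\vee .
\]
\end{constr}

The standard inner product is $G$-invariant, so $M^*\otimes\Q\cong M\otimes\Q$ and $[M_k^*]=[M_k]$. Proposition \ref{propLie} yields
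\begin{equation}\label{eqLieB}
[\Lie B]=2[M_k]-2[N]+2[N^\sigma],\qquad[\Lie B^\vee]=2[M_k]+2[N]-2[N^\sigma].
\end{equation}

We now define some elements of $W[G]$. Let $\Gamma\subseteq S_n$ be generated by an $(n-1)$-cycle fixing $0$. The subgroup $H=\Gamma^{\Z/\ell}\rtimes\Z/\ell$ of $G$ has order prime to $p$. For $a\in\Z/\ell$, let $\psi_a:H\to\Z/\ell\to W^\times$ be the character sending $t$ to the Teichm\"uller lift of $\zeta^a$. Regard $S_n$ as the factor of $G$ with index $j=0$, and consider the idempotents
\[
e_a=\frac1{|H|}\sum_{h\in H}\psi_a(h)^{-1}h,\qquad\varepsilon=\frac1{n-1}\sum_{\gamma\in\Gamma}\gamma .
\]
Finally, let $\tau_0=1$, and let $\tau_i\in S_n$ be the transposition $(0\ i)$ for $0<i<n$.

\begin{lemma}\label{lemidentity}
As endomorphisms of $M\otimes W$, the idempotent $e_a$ has rank $1$, the idempotent $1-\varepsilon$ has rank $n-2$, and
\begin{equation}\label{eqidentity}
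\ell\sum_{i=0}^{n-1}(1-\varepsilon)\,\tau_i\,e_a\,\tau_i\,(1-\varepsilon)=\frac n{n-1}\,(1-\varepsilon).
\end{equation}
\end{lemma}
\begin{proof}
We may invert $p$. Let $v_i\in L$ be the vector with $i$-th coordinate $n-1$ and all other coordinates $-1$, and let $\varepsilon_i$ be the orthogonal projection onto the line through $v_i$. The $\Gamma$-invariants of $L$ are spanned by $v_0$. Hence $\varepsilon$ acts as $\varepsilon_0$ on $L_0$ and as the identity on the other summands, which gives the rank of $1-\varepsilon$. Further, the $\Gamma^{\Z/\ell}$-invariants of $M$ form the regular representation of $\Z/\ell$, which gives the rank of $e_a$.

Both sides of \eqref{eqidentity} vanish on $L_j$ for $j\neq0$ and take values in $L_0$. Among the powers of $t$, only the identity maps $L_0$ to itself. So the component of $e_a$ from $L_0$ to $L_0$ is $\varepsilon_0/\ell$. Since $\tau_i\varepsilon_0\tau_i=\varepsilon_i$, the left hand side acts on $L_0$ as
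\[
(1-\varepsilon_0)\Big(\sum_i\varepsilon_i\Big)(1-\varepsilon_0).
\]
The operator $\sum_i\varepsilon_i$ has trace $n$ and commutes with $S_n$, which acts absolutely irreducibly on $L\otimes\Q$. It is therefore the scalar $n/(n-1)$.
\end{proof}

\begin{prop}\label{propobstr}
If $B$ or $B^\vee$ lifts to a $G$-abelian scheme over a test ring $R$, then $p=0$ in $R$.
\end{prop}
\begin{proof}
Let $\mathcal B$ be a lift of $B$, and let $I\subseteq\Z[G]$ be the annihilator of $M$. Since $B$ is equivariantly isogenous to $E\otimes M^2$, the ideal $I$ acts by zero on $B$. By rigidity \cite[Corollary 6.2]{GIT}, the map $\End(\mathcal B)\to\End(B)$ is injective. So $I$ acts by zero on $\mathcal B$, and hence on the free $R$-module $\Lie\mathcal B$. As $W$ is flat over $\Z$, the annihilator of $M\otimes W$ in $W[G]$ is $I\otimes W$. It follows that \eqref{eqidentity} holds on $\Lie\mathcal B$.

The image of an idempotent of $W[G]$ on $\Lie\mathcal B$ is a free $R$-module, whose rank can be computed on $\Lie B$ from \eqref{eqLieB}. The idempotent $e_1$ has rank $1$ on $M_k$ and on $N$, and rank $0$ on $N^\sigma$. Thus
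\[
e_1\Lie\mathcal B=0 .
\]
The idempotent $1-\varepsilon$ has rank $n-2$ on $M_k$, and it vanishes on $N$ and $N^\sigma$. Thus $(1-\varepsilon)\Lie\mathcal B$ is free of rank $2(n-2)>0$. By \eqref{eqidentity} with $a=1$, this module is killed by $n$. So $n=0$ in $R$, and $n/p$ is a unit.

For $B^\vee$, the same argument applies with $e_p$ in place of $e_1$.
\end{proof}

\section{Lifting Fourier--Mukai partners}\label{parpartners}

In this section we turn the equivariant statements of \S\ref{parabelian} into statements about projective varieties. In \S\ref{subparbundle} we attach to a $G$-abelian variety $C$ a smooth projective variety $\lan C\ran$, and in \S\ref{subpardescend} we show that $\lan C\ran$ lifts over a test ring only if $C$ does. The two counterexamples follow in \S\ref{subparmain} and \S\ref{subparunram}.

\subsection{The varieties $\lan C\ran$}\label{subparbundle}

For a finite group $G$ of order at least $5$, we fix a smooth projective surface $\mathcal Z$ over $W$ with a free action of $G$, whose closed fibre $Z$ is connected and satisfies
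\begin{equation}\label{eqZ}
H^1(Z,\ooo_Z)=H^0(Z,\Omega^1_Z)=H^0(Z,T_Z)=H^0(Z,\Lambda^2T_Z)=0.
\end{equation}
Such a surface exists by Lemma \ref{lemGS}.

\begin{mydef}
For a $G$-abelian variety $C$, we put $\lan C\ran:=(C\times Z)/G$.
\end{mydef}

This is a smooth projective variety, and an abelian scheme over $S=Z/G$. By descent along $Z\to S$, its dual is $\lan C^\vee\ran$, and $\lan C\times C'\ran=\lan C\ran\times_S\lan C'\ran$.

We recall the Fourier--Mukai transform for abelian schemes \cite[Theorem 1.1]{Muk}, \cite[\S1.2]{Lau}. Let $X\to T$ be an abelian scheme of relative dimension $d$ over a smooth projective variety, with dual $Y\to T$ and Poincar\'e bundle $\mathcal P$ on $X\times_TY$. Then
\begin{enumerate}
\item[(F1)] the functor $\Phi=R\pr_{X*}(\mathcal P\otimes\pr_Y^*-)$ is an equivalence from the bounded derived category of $Y$ to that of $X$, both with coherent and with quasi-coherent cohomology;
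\item[(F2)] the sheaf $R^i\pr_{Y*}\mathcal P$ vanishes for $i\neq d$, and for $i=d$ it is a line bundle $\mathcal L$ on the zero section of $Y$.
\end{enumerate}

\begin{prop}\label{proppartners}
Let $C$ and $C'$ be $G$-abelian varieties.
\begin{enumerate}
\item The varieties $\lan C\times C'\ran$ and $\lan C\times C'^\vee\ran$ are dual abelian schemes over $\lan C\ran$. In particular, they are derived equivalent.
\item If $C$ lifts to a projective $G$-abelian scheme over a complete discrete valuation ring $V$, then $\lan C\ran$ has a smooth projective lift over $V$.
\end{enumerate}
\end{prop}
\begin{proof}
For (1), pull back the dual abelian schemes $\lan C'\ran$ and $\lan C'^\vee\ran$ along $\lan C\ran\to S$ and apply (F1). For (2), let $\mathcal C$ be the lift and take $(\mathcal C\times_V\mathcal Z_V)/G$. The action is free, so the quotient is smooth and its formation commutes with passage to the closed fibre.
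\end{proof}

\subsection{From lifts of $\lan C\ran$ to lifts of $C$}\label{subpardescend}

The next argument pushes a lift forward along a morphism, as in \cite{LS}.

\begin{prop}\label{propdescend}
Let $Y'$ be a smooth proper variety birational to $\lan C\ran$. If $Y'$ lifts over a test ring $R$, then $C$ lifts to a $G$-abelian scheme over $R$.
\end{prop}
\begin{proof}
The fundamental group is a birational invariant of smooth proper varieties \cite[X.3.4]{SGA1}. Hence there is a $G$-torsor $P\to Y'$ such that $P$ is equivariantly birational to $C\times Z$. The resulting rational map to the abelian variety $C$ extends to an equivariant morphism $q:P\to C$. By \cite[Theorem 1]{CR}, the higher direct images of the structure sheaf agree for two smooth varieties which are properly birational over a common base. Comparing $q$ with the projection $C\times Z\to C$ and using \eqref{eqZ}, we get
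\[
q_*\ooo_P=\ooo_C,\qquad R^1q_*\ooo_P=0.
\]

Given a lift of $Y'$ over $R$, the \'etale torsor $P$ lifts uniquely to a $G$-torsor $\wt P$ over it. For an affine open $U\subseteq C$, we have $H^1(q^{-1}U,\ooo_P)=0$. By Lemma \ref{lemflat}, the algebra $\Gamma(q^{-1}U,\ooo_{\wt P})$ is flat over $R$ with reduction $\ooo_C(U)$. So the ringed space $\mathcal C=(C,q_*\ooo_{\wt P})$ is a lift of $C$. Since $q$ is equivariant, the action of $G$ on $\wt P$ induces an action on $\mathcal C$ which lifts the given one.

The scheme $\mathcal C$ is smooth and proper over $R$. After choosing a section through the origin, it is an abelian scheme \cite[Theorem 6.14]{GIT}, and each of its automorphisms is uniquely a group automorphism followed by a translation \cite[Corollary 6.4]{GIT}. Discarding the translations makes $\mathcal C$ into a $G$-abelian scheme lifting $C$.
\end{proof}

\subsection{The main theorem}\label{subparmain}

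With $G$, $A$, $A'$ and $B$ as in Construction \ref{constrwreath}, we put
\begin{equation}\label{eqXY}
X=\lan A\times A'\ran,\qquad Y=\lan A\times A'^\vee\ran=\lan B\ran .
\end{equation}

\begin{theorem}\label{thmmain}
The smooth projective varieties $X$ and $Y$ have the following properties.
\begin{enumerate}
\item Their bounded derived categories of coherent sheaves are $k$-linearly equivalent.
\item $X$ has a smooth projective lift over every ramified complete discrete valuation ring of characteristic zero, in particular over $W[\sqrt p]$.
\item If $Y$, or any smooth proper variety birational to $Y$, lifts over a noetherian local ring $R$, then $p=0$ in $R$.
\end{enumerate}
\end{theorem}
\begin{proof}
Part (1) is Proposition \ref{proppartners}(1). Part (2) follows from Propositions \ref{propram} and \ref{proppartners}(2). For (3), Propositions \ref{propdescend} and \ref{propobstr} show that $p$ vanishes in $R/\m^r$ for every $r$. Hence $p=0$ by Krull's intersection theorem.
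\end{proof}

\begin{remark}
The theorem says that a versal deformation ring of $Y$ is killed by $p$, whereas that of $X$ has a point of characteristic zero. The two varieties are already distinguished by the test ring $W[\sqrt p]/(p\sqrt p)$, whose maximal ideal has cube zero. The construction commutes with extension of the algebraically closed field $k$, so enlarging the residue field does not produce lifts of $Y$ either.
\end{remark}

\subsection{Algebraic lifts over the Witt vectors}\label{subparunram}

\begin{theorem}\label{thmunram}
There are derived equivalent smooth projective varieties $X_1$ and $Y_1$ over $k$ such that $X_1$ has a smooth projective lift over $W$, while $Y_1$ has no proper lift over any discrete valuation ring of characteristic zero.
\end{theorem}
\begin{proof}
In this proof we take $G=\Z/\ell$ and $M=\Z[G]$. Let $N$ be as in \eqref{eqN}, and let $N'$ be the sum of the lines $k_a$ with $a\neq\pm1$. Both subspaces are self-dual and defined over $\F_{p^2}$. Put
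\[
B_1=A(M,N)\times A(M,N')^\vee,\qquad X_1=\lan A(M,N)\times A(M,N')\ran,\qquad Y_1=\lan B_1\ran.
\]
By Propositions \ref{propunram} and \ref{proppartners}, $X_1$ is derived equivalent to $Y_1$ and has a smooth projective lift over $W$. Since $[N']=[M_k]-[N]$, Proposition \ref{propLie} gives
\[
[\Lie B_1]=2[M_k]-2[N]+2[N^\sigma].
\]
So neither $k_1$ nor $k_{-1}$ occurs in $H^0(B_1\times Z,\Omega^1)=(\Lie B_1)^*$.

Suppose that $Y_1$ has a proper lift over a discrete valuation ring $V$ of characteristic zero. We may assume that $V$ is complete, with fraction field $K$. The $G$-torsor $B_1\times Z\to Y_1$ lifts \cite[X.2.1]{SGA1}, and we obtain a smooth proper $V$-scheme $\wt P$ with an action of $G$ and closed fibre $B_1\times Z$. Let $\psi:G\to V^\times$ be the character lifting $k_1$. The reduction of the finite $V$-module $H^0(\wt P,\Omega^1_{\wt P/V})$ injects into $H^0(B_1\times Z,\Omega^1)$, and $|G|$ is invertible in $V$. Hence neither $\psi$ nor $\psi^{-1}$ occurs in $H^0(\wt P_K,\Omega^1)$.

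Descend $\wt P_K$, the action and $\psi$ to a finitely generated subfield of $K$, and embed this subfield in $\mathbb C$. For the resulting smooth proper complex variety $P$, we have the Hodge decomposition
\[
H^1(P,\mathbb C)=H^0(P,\Omega^1)\oplus\overline{H^0(P,\Omega^1)} .
\]
Thus $\psi$ does not occur in $H^1(P,\mathbb C)$. On the other hand, for a prime $r\ne p$, smooth and proper base change identifies $H^1(P,\Q_r)$ equivariantly with $H^1_{\text{\'et}}(B_1\times Z,\Q_r)$. This contains $H^1_{\text{\'et}}(B_1,\Q_r)\cong\Q_r[G]^4$, because $B_1$ is equivariantly isogenous to $E^2\otimes\Z[G]$. So every character of $G$ occurs in $H^1(P,\mathbb C)$, a contradiction.
\end{proof}

\section{Lifting prestacks}\label{parprestacks}

In this section we return to the varieties \eqref{eqXY} and determine what the lift of $X$ means for $Y$. After fixing the terminology in \S\ref{subparprestack}, we show in \S\ref{subpartransport} that a lift of an abelian scheme as a sheaf of algebras induces a lift of its dual as a prestack. In \S\ref{subpartwists} we apply this twice: once to construct a prestack lift of $Y$, and once to show that its twists cannot be removed.

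\subsection{Prestack lifts}\label{subparprestack}

\begin{mydef}\label{defprestack}
Let $Y$ be a variety and $R$ a test ring. A \emph{prestack lift} $(\A,f,c)$ of $Y$ over $R$ consists of the following data, indexed by the affine opens of $Y$:
\begin{itemize}
\item for every $U$, a flat associative unital $R$-algebra $\A(U)$ with an isomorphism $\A(U)\otimes_Rk\cong\ooo_Y(U)$;
\item for $U_0\supseteq U_1$, an $R$-algebra morphism $f_{01}:\A(U_0)\to\A(U_1)$ lifting the restriction;
\item for $U_0\supseteq U_1\supseteq U_2$, an element $c_{012}\in\A(U_2)$ lifting $1$.
\end{itemize}
For all chains of affine opens and all $a\in\A(U_0)$, we require
\begin{equation}\label{eqprestack}
c_{012}\,f_{12}(f_{01}(a))=f_{02}(a)\,c_{012},\qquad c_{013}\,c_{123}=c_{023}\,f_{23}(c_{012}).
\end{equation}
A prestack lift over a complete discrete valuation ring $V$ is a compatible system of prestack lifts over the rings $V/\m_V^r$.
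\end{mydef}

Together with the associativity of the multiplications $m$ and the multiplicativity of $f$, the identities \eqref{eqprestack} are the four components of the Maurer--Cartan equation of \cite[\S4.3]{DHL}.

There are two special cases. If all twists equal $1$, then $\A$ is a presheaf, and its sheafification is a sheaf of flat $R$-algebras with reduction $\ooo_Y$. If all the algebras $\A(U)$ are commutative, then $f_{12}f_{01}=f_{02}$ whatever the twists are, and sheafification yields a lift of $Y$ as a scheme.

\subsection{Transport along the Fourier--Mukai transform}\label{subpartransport}

The following construction is in the spirit of \cite{Low,Toda}. For complex tori, the exchange of noncommutative and gerby deformations under duality is the subject of \cite{BBP}.

\begin{prop}\label{proptransport}
Let $X\to T$ and $Y\to T$ be dual abelian schemes as in \S\ref{subparbundle}. Let $\wt\ooo$ be a sheaf of flat associative algebras over a test ring $R$, with reduction $\ooo_X$. Then $Y$ has a prestack lift $\A$ over $R$ with the following property:
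\begin{enumerate}
\item[$(*)$] for every affine open $U\subseteq Y$, there is an $R$-flat left $\A(U)$-module with reduction $\Gamma(U,\mathcal L)$.
\end{enumerate}
A compatible system of sheaves $\wt\ooo$ over the rings $V/\m_V^r$ gives a prestack lift over $V$.
\end{prop}
\begin{proof}
For an affine open $j:U\to Y$, put $\mathcal F_U=\Phi(j_*\ooo_U)$. The projection $X\times_TU\to X$ is affine, so $\mathcal F_U$ is a sheaf. For $U_0\supseteq U_1$, property (F1) and adjunction give
\[
\Ext^i_X(\mathcal F_{U_0},\mathcal F_{U_1})=H^i(U_1,\ooo_Y),
\]
which vanishes for $i\neq0$. By Lemma \ref{lemobstr}, each $\mathcal F_U$ lifts to an $R$-flat left $\wt\ooo$-module $\wt{\mathcal F}_U$. By Lemma \ref{lemflat}, $\Hom(\wt{\mathcal F}_{U_0},\wt{\mathcal F}_{U_1})$ is flat over $R$ with reduction $\ooo_Y(U_1)$.

Put $\A(U)=\End(\wt{\mathcal F}_U)$. For $U_0\supseteq U_1$, choose $\delta_{01}:\wt{\mathcal F}_{U_0}\to\wt{\mathcal F}_{U_1}$ lifting $1\in\ooo_Y(U_1)$, and take the identity if $U_0=U_1$. The map
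\[
\A(U_1)\longrightarrow\Hom(\wt{\mathcal F}_{U_0},\wt{\mathcal F}_{U_1}):b\longmapsto b\,\delta_{01}
\]
is a map of flat $R$-modules which is bijective modulo $\m$, hence bijective. We can therefore define $f$ and $c$ by
\[
f_{01}(a)\,\delta_{01}=\delta_{01}\,a,\qquad \delta_{02}=c_{012}\,\delta_{12}\,\delta_{01}.
\]
Then $f_{01}$ is an algebra morphism lifting the restriction, and $c_{012}$ lifts $1$. The first identity in \eqref{eqprestack} is obtained by expressing $\delta_{02}\,a$ in two ways as a multiple of $\delta_{12}\delta_{01}$. The second is obtained by expressing $\delta_{03}$ in two ways as a multiple of $\delta_{23}\delta_{12}\delta_{01}$.

By (F2), the group $H^i(X,\mathcal F_U)=H^i(X\times_TU,\mathcal P)$ vanishes for $i\neq d$ and equals $\Gamma(U,\mathcal L)$ for $i=d$. By Lemma \ref{lemflat}, the $\A(U)$-module $H^d(X,\wt{\mathcal F}_U)=\Ext^d(\wt\ooo,\wt{\mathcal F}_U)$ is as required in $(*)$.

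Finally, Lemmas \ref{lemflat} and \ref{lemobstr} allow us to extend the choices of $\wt{\mathcal F}_U$ and $\delta_{01}$ from $V/\m_V^r$ to $V/\m_V^{r+1}$.
\end{proof}

For the varieties $\lan C\ran$, property $(*)$ is very restrictive.

\begin{lemma}\label{lemcomm}
Let $C$ be a $G$-abelian variety, and let $\mathcal L$ be a line bundle on the zero section of $\lan C\ran\to S$. If a prestack lift $\A$ of $\lan C\ran$ over a test ring $R$ satisfies $(*)$, then all the algebras $\A(U)$ are commutative.
\end{lemma}
\begin{proof}
We use induction on the length of $R$. Choose $0\neq\eta\in\m$ with $\m\eta=0$; we may assume that the algebras $\A(U)/\eta\A(U)$ are commutative. By flatness, $\eta\A(U)\cong\ooo(U)$, and we can write
\[
ab-ba=\eta\,\{\bar a,\bar b\}
\]
for an alternating biderivation $\{-,-\}$ of $\ooo(U)$. These biderivations are compatible with restriction, since the $f_{01}$ are algebra morphisms. So they define a global bivector field $\pi$ on $\lan C\ran$, and we must show that $\pi=0$.

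Let $U$ be so small that $\Gamma(U,\mathcal L)\cong\ooo(U)/J$, where $J$ is the ideal of the zero section. The flat module $Q$ provided by $(*)$ is then cyclic, say $Q=\A(U)/\wt J$ for a left ideal $\wt J$ which maps onto $J$. For $a,b\in\wt J$, the commutator $\eta\{\bar a,\bar b\}$ lies in $\wt J$, so it kills the generator of $Q$. As $\eta Q\cong\ooo(U)/J$, we conclude that $\{J,J\}\subseteq J$. In other words, $\pi$ vanishes on the conormal bundle of the zero section.

By \eqref{eqZ} and the K\"unneth formula, the pullback of $\pi$ to $C\times Z$ is a constant bivector in $\Lambda^2\Lie C$. The conormal bundle of $\{0\}\times Z$ has fibre $(\Lie C)^*$, so this constant is zero.
\end{proof}

\subsection{Twists are necessary}\label{subpartwists}

\begin{theorem}\label{thmprestack}
Let $Y$ be the variety from Theorem \ref{thmmain}.
\begin{enumerate}
\item $Y$ has a prestack lift over every ramified complete discrete valuation ring of characteristic zero.
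\item Let $(\A,f,c)$ be a prestack lift of $Y$ over a test ring in which $p\neq0$. Then some algebra $\A(U)$ is noncommutative, and some twist $c_{012}$ is different from $1$.
\end{enumerate}
\end{theorem}
\begin{proof}
For (1), apply Proposition \ref{proptransport} to the dual abelian schemes $X$ and $Y$ over $\lan A\ran$, and to the lift of $X$ from Theorem \ref{thmmain}.

For (2), let $R$ be the test ring. If all $\A(U)$ were commutative, then $Y$ would lift over $R$ as a scheme, contradicting Theorem \ref{thmmain}(3).

Suppose that all twists equal $1$, so that $\ooo_Y$ lifts to a sheaf of flat $R$-algebras. We now regard $Y=\lan B\ran$ as an abelian scheme over $S$, with dual $\lan B^\vee\ran$. By Proposition \ref{proptransport}, $\lan B^\vee\ran$ has a prestack lift over $R$ satisfying $(*)$. This lift is commutative by Lemma \ref{lemcomm}, so $\lan B^\vee\ran$ lifts over $R$ as a scheme. By Proposition \ref{propdescend}, $B^\vee$ lifts to a $G$-abelian scheme over $R$, and Proposition \ref{propobstr} gives $p=0$ in $R$.
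\end{proof}

\appendix

\section{Godeaux--Serre surfaces}

We recall the construction of Godeaux and Serre \cite[\S20]{Ser58}, carried out over $W$ as in \cite{Ray}.

\begin{lemma}\label{lemGS}
Let $G$ be a finite group of order at least $5$. There is a smooth projective $W$-scheme $\mathcal Z$ of relative dimension $2$ with a free action of $G$, whose closed fibre $Z$ is connected and satisfies \eqref{eqZ}.
\end{lemma}
\begin{proof}
Let $\mathbb P=\mathbb P^r_W$ be the projective space on $W[G]^3$, so that $r+1=3|G|$. An eigenspace of $g\neq1$ in $k[G]^3$ has dimension at most $3|G|/2$. Hence the open subset $\mathbb P^\circ$ on which $G$ acts freely has a complement of codimension at least $3$ in $\mathbb P_k$.

For a suitable $s\geq2$, the invariant forms of degree $s$ embed $\mathbb P/G$ in a projective space over $W$. The open subset $\mathbb P^\circ/G$ is smooth over $W$. By Bertini's theorem, $r-2$ general hyperplanes over $k$ cut the closed fibre of $\mathbb P/G$ in a smooth surface contained in $\mathbb P^\circ/G$. Lift these hyperplanes to $W$. By properness and the Jacobian criterion, their intersection with $\mathbb P/G$ lies in $\mathbb P^\circ/G$ and is smooth over $W$. Let $\mathcal Z$ be its inverse image in $\mathbb P$.

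The closed fibre $Z$ is a smooth complete intersection surface. So it is connected, and $H^1(Z,\ooo_Z)=H^0(Z,\Omega_Z^1)=0$ by \cite[Th\'eor\`eme 1.5]{Del}. Its canonical bundle is $\omega_Z=\ooo_Z(s(r-2)-r-1)$, which is very ample since $r\geq14$. Therefore $\Lambda^2T_Z=\omega_Z^{-1}$ has no nonzero sections, and neither does $T_Z\cong\Omega^1_Z\otimes\omega_Z^{-1}$, which embeds in $\Omega^1_Z$.
\end{proof}

\section{Lifting modules}

Let $X$ be a $k$-scheme, $R$ a test ring, and $\wt\ooo$ a sheaf of flat associative $R$-algebras with $\wt\ooo\otimes_Rk=\ooo_X$. A \emph{lift} of an $\ooo_X$-module $\mathcal F$ is an $R$-flat left $\wt\ooo$-module $\wt{\mathcal F}$ with $\wt{\mathcal F}\otimes_Rk=\mathcal F$. We record two standard facts (compare \cite[IV.3.1]{Ill}), with proofs which do not use commutativity of $\wt\ooo$. Both rest on the following consequence of flatness: for a quotient $R'$ of $R$ and a module $\mathcal G$ over $\wt\ooo'=\wt\ooo\otimes_RR'$, we have
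\begin{equation}\label{eqchange}
\Ext^i_{\wt\ooo}(\wt{\mathcal F},\mathcal G)=\Ext^i_{\wt\ooo'}(\wt{\mathcal F}\otimes_RR',\mathcal G).
\end{equation}

\begin{lemma}\label{lemflat}
Let $\wt{\mathcal F}$ and $\wt{\mathcal G}$ be lifts of $\mathcal F$ and $\mathcal G$, and suppose that $\Ext^i_X(\mathcal F,\mathcal G)=0$ for $i=d\pm1$. Then $\Ext^d_{\wt\ooo}(\wt{\mathcal F},\wt{\mathcal G})$ is flat over $R$, and its formation commutes with passage to quotients of $R$. In particular, its reduction is $\Ext^d_X(\mathcal F,\mathcal G)$.
\end{lemma}
\begin{proof}
For a finite $R$-module $Q$, put $h^i(Q)=\Ext^i_{\wt\ooo}(\wt{\mathcal F},\wt{\mathcal G}\otimes_RQ)$. By \eqref{eqchange}, $h^{d\pm1}(k)=0$, so $h^{d\pm1}=0$ by induction on the length. Hence $h^d$ is an exact $R$-linear functor. It follows that $h^d(Q)=h^d(R)\otimes_RQ$ and that $h^d(R)$ is flat. Now take $Q=R'$ and apply \eqref{eqchange} again.
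\end{proof}

\begin{lemma}\label{lemobstr}
If $\Ext^2_X(\mathcal F,\mathcal F)=0$, then every lift of $\mathcal F$ over a quotient of $R$ extends to a lift over $R$.
\end{lemma}
\begin{proof}
It suffices to treat a lift $\mathcal F'$ over $R'=R/\eta R$, where $\eta\ne0$ and $\m\eta=0$. We have $\mathcal{T}\!or_1^{\wt\ooo}(\wt\ooo',\mathcal F')=\eta R\otimes_{R'}\mathcal F'\cong\mathcal F$. The change of rings spectral sequence gives an exact sequence
\[
\Ext^1_{\wt\ooo}(\mathcal F',\mathcal F)\longrightarrow\Hom_X(\mathcal F,\mathcal F)\longrightarrow\Ext^2_{\wt\ooo'}(\mathcal F',\mathcal F)=\Ext^2_X(\mathcal F,\mathcal F)=0 .
\]
A preimage of the identity is an extension $0\to\mathcal F\to\wt{\mathcal F}\to\mathcal F'\to0$ in which multiplication by $\eta$ induces an isomorphism $\mathcal F'\otimes_Rk\to\mathcal F$. Then $\wt{\mathcal F}\otimes_RR'=\mathcal F'$, and $\wt{\mathcal F}$ is flat by the local criterion.
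\end{proof}

\end{document}
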